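\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\epsilon}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\SLt}{\widetilde{SL}_2(\R)}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Curvature homogeneous metrics on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-homogeneous metrics with constant Ricci eigenvalues on $\Sph^3$. For a suitable fixed curvature tensor they form families of arbitrarily large dimension. When two of the eigenvalues agree, we determine for which eigenvalues, and on which closed $3$-manifolds, there are examples that are not locally homogeneous.
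\end{abstract}

\maketitle

A Riemannian manifold is curvature homogeneous if its curvature tensors at any two points correspond under a linear isometry of the tangent spaces. In dimension three this says that the eigenvalues of the Ricci tensor are constant. I.~Singer \cite{Si} asked whether the condition implies local homogeneity. It does not, as the complete non-compact examples of K.~Sekigawa and H.~Takagi show \cite{Se,Ta}. In dimension three, O.~Kowalski \cite{Ko} proved that local solutions with a double Ricci eigenvalue depend on two functions of one variable, and K.~Yamato \cite{Ya} found complete examples with distinct eigenvalues. See \cite{BKV} for a survey.

The compact case has seemed far more rigid. As noted in \cite{VZ,BFZ}, the only compact examples in the literature which are not locally homogeneous come from the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner \cite{FKM}, which start in dimension $14$. L.~Verdiani and W.~Ziller \cite{VZ} searched the simply connected cohomogeneity one $4$-manifolds for further examples, and proved that the compact ones are all symmetric. A conjecture of Gromov, see \cite{TV,SW2}, predicts that on a closed manifold the isometry classes of curvature homogeneous metrics with a given curvature tensor form a finite dimensional space.

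We show that the three-sphere already carries a large supply of examples.

\begin{main}\label{A}
For every real number $b\ge 2$ and every integer $d\ge1$, there is a smooth $d$-parameter family of pairwise non-isometric real analytic metrics on $\Sph^3$ with constant Ricci eigenvalues $(2,-b,-b)$ and finite isometry group.
\end{main}

For $b=2$ these metrics have, at every point, the curvature tensor of the Heisenberg group $\Nil$, and for $b>2$ that of a left invariant metric on $\SLt$. The moduli space in Gromov's conjecture thus contains cubes of every dimension, and the conjecture as stated fails for $\Sph^3$. The volume of our metrics grows with $d$, so Theorem~\ref{A} does not contradict the weaker assertion that this space is locally finite dimensional. Products with round spheres give closed simply connected examples in all dimensions at least $5$.

If two Ricci eigenvalues agree, we can answer Singer's question for closed $3$-manifolds exactly, in terms of both curvature and topology. All manifolds are assumed to be connected.

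\begin{main}\label{B}
There exists a closed $3$-manifold with constant Ricci eigenvalues $(\lambda,\rho,\rho)$ which is not locally homogeneous if and only if
$$\lambda>0\quad\text{ and }\quad \rho<-\lambda/5.$$
In that case the manifold can be chosen to be $\Sph^3$.
\end{main}

\begin{main}\label{C}
A closed $3$-manifold admits a metric which is not locally homogeneous and has constant Ricci eigenvalues, two of them equal, if and only if it admits one of the Thurston geometries $\Sph^3$, $\Nil$ or $\SLt$.
\end{main}

The case of three distinct eigenvalues is not treated here. Rigidity for $\lambda\le0$ is contained in the work of B.~Schmidt and J.~Wolfson \cite{SW1}, see also \cite{FZ}, and we include a short proof. In \cite{SW3} the same authors constructed compact examples with eigenvalues $(2,\rho,\rho)$ where $\rho$ is allowed to vary. The local problem, including integrable cases related to holomorphic curves, has also been studied by R.~Bryant in lectures. Our local normal form should be regarded as a version of the local theory of Kowalski and Bryant. What is new is the global existence, and the sharp rigidity for $\lambda>0$.

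The idea of the proof is the following. When $\lambda>0$, the unit eigenvector field of $\lambda$ need not be Killing, but its flow preserves an auxiliary transverse metric $h$. The failure to be Killing is measured by a holomorphic section of a line bundle over the space of orbits. The curvature condition becomes a vortex equation for this section, coupled to the Gauss curvature of $h$. On the two-sphere we solve this system with zeros of arbitrarily high order at the poles, and then show that the zeros can be pulled apart. The linearized operator need not be invertible, but the conformal invariance of the system shows that moving the zeros accounts for its cokernel.

Section 1 contains the structure equations and the case $\lambda\le0$. In Section 2 we reduce the case $\lambda>0$ to an elliptic system on a surface, and in Section 3 we prove rigidity for $\rho\ge-\lambda/5$. The rotationally symmetric solutions in Section 4 complete Theorem~\ref{B}. Theorem~\ref{C} is proved in Section 5, and Theorem~\ref{A} in Section 6.

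\section{Preliminaries}

Let $(M^3,g)$ have constant Ricci eigenvalues $(\lambda,\rho,\rho)$. We assume $\lambda\ne\rho$, since otherwise $g$ has constant curvature, and set $\kappa=\lambda/2$. Let $\xi$ be a local unit eigenvector field for $\lambda$. Planes containing $\xi$ have curvature $\kappa$, and $\xi^\perp$ has curvature $\rho-\kappa$.

Choose an orthonormal coframe $\omega^1,\omega^2,\eta$ with $\eta$ dual to $\xi$, and put $\omega=\omega^1+i\omega^2$ and $\Omega=\frac i2\,\omega\wedge\bar\omega$. The Levi-Civita connection consists of a real $1$-form $\varphi$ and a complex $1$-form $\vartheta$, uniquely determined by
\begin{equation}\label{first}
d\omega=i\varphi\wedge\omega+i\eta\wedge\vartheta,\qquad d\eta=\Im(\bar\vartheta\wedge\omega).
\end{equation}
The condition on the Ricci tensor is equivalent to
\begin{equation}\label{second}
d\vartheta=i\varphi\wedge\vartheta+i\kappa\,\eta\wedge\omega,\qquad
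d\varphi=\tfrac i2\,\vartheta\wedge\bar\vartheta+(\rho-\kappa)\,\Omega.
\end{equation}

\begin{lem}\label{bianchi}
We have $\vartheta=\tau\omega+\sigma\bar\omega$ with $\tau$ real, $\tau^2-|\sigma|^2=\kappa$, and
\begin{equation}\label{codazzi}
d\tau\wedge\omega+(d\sigma-2i\sigma\varphi)\wedge\bar\omega=0.
\end{equation}
The function $\tau^2$ is independent of the coframe, and $g$ is locally homogeneous if and only if $\tau^2$ is constant.
\end{lem}

\begin{proof}
Since $d\eta\wedge\omega=-\Omega\wedge\vartheta$, differentiating the first equation in \eqref{second} gives $(\rho-\lambda)\,\Omega\wedge\vartheta=0$. Hence $\vartheta=\tau\omega+\sigma\bar\omega$ for complex functions $\tau,\sigma$. It follows that
$$d\Omega=i(\tau-\bar\tau)\,\eta\wedge\Omega,\qquad d(\tfrac i2\vartheta\wedge\bar\vartheta)=-\kappa\, d\Omega.$$
Differentiating the second equation in \eqref{second} thus gives $(\rho-\lambda)\,d\Omega=0$, so $\tau$ is real. The first equation now reads
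$$d\tau\wedge\omega+(d\sigma-2i\sigma\varphi)\wedge\bar\omega=i(\kappa-\tau^2+|\sigma|^2)\,\eta\wedge\omega .$$
The coefficient of $\eta\wedge\omega$ is real on the left and imaginary on the right, and hence both sides vanish.

Since $d\eta=2\tau\Omega$, the function $\tau^2$ is an invariant of $g$. Suppose that it is constant. Replacing $\omega$ by $e^{i\chi}\omega$ changes $(\varphi,\vartheta,\sigma)$ into $(\varphi+d\chi,e^{i\chi}\vartheta,e^{2i\chi}\sigma)$. If $\sigma\neq0$, we can therefore make $\sigma$ a positive constant. Then \eqref{codazzi} forces $\varphi=0$, and the coframe has constant structure functions. If $\sigma=0$, the coframe $(\omega,\eta,\varphi)$ on the circle bundle of adapted frames has constant structure functions. In both cases $g$ is locally homogeneous.
\end{proof}

Notice that \eqref{codazzi} implies $\xi(\tau)=0$ and $\xi(\sigma)=2i\sigma\varphi(\xi)$, and that the flow of $\xi$ preserves $\eta$.

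\begin{prop}\label{nonpos}
If $M$ is closed and $\lambda\le0$, then $g$ is locally homogeneous.
\end{prop}

\begin{proof}
After passing to a finite cover, $\xi$ and $\tau$ are globally defined. Along an orbit of $\xi$ choose the coframe with $\varphi(\xi)=0$, so that $\tau$ and $\sigma$ are constant, and identify $\xi^\perp$ with $\C$ via $\omega$. By \eqref{first}, the differential of the time $r$ flow on $\xi^\perp$ is $e^{rC}$, where
$$C\zeta=i(\tau\zeta+\sigma\bar\zeta),\qquad C^2=-\kappa\Id .$$
The form $d\tau$ is bounded and invariant under the flow. If $\ell$ is its value at the initial point, then $\ell\circ e^{-rC}$ is thus bounded for $r\in\R$. For $\kappa<0$ this implies $\ell=0$, and hence $\tau$ is constant.

For $\kappa=0$ it implies $\ell\circ C=0$. Near a point with $\tau\ne0$ choose the coframe with $\sigma=\tau$. Then $\vartheta=2\tau\omega^1$, and $d\tau\circ C=0$ says that $d\tau\wedge\omega^1=0$. The real and imaginary parts of $d\vartheta=i\varphi\wedge\vartheta$ give $d\omega^1=0$ and $\varphi\wedge\omega^1=0$. Since $d\omega^1=-\varphi\wedge\omega^2$, we get $\varphi=0$. But then \eqref{second} gives $\rho=0=\lambda$, which we excluded. Thus $\tau\equiv0$.
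\end{proof}

\section{The form of the metric}

From now on $\lambda>0$. We scale the metric so that the eigenvalues are $(2,-b,-b)$. Then $\tau^2\ge1$, and replacing $\omega$ by $\bar\omega$ if necessary, $\tau\ge1$. Define
$$\alpha=\tfrac12(\omega+\vartheta),\qquad \beta=\tfrac12(\bar\omega-\bar\vartheta).$$
By Lemma~\ref{bianchi}, $\beta=-\frac{\bar\sigma}{1+\tau}\,\alpha$ and the kernel of $\alpha$ is spanned by $\xi$. The tensor $h$ and the function $t\in[0,1)$ given by
$$h=|\alpha|^2,\qquad |\beta|^2=t^2h,\qquad t^2=\frac{\tau-1}{\tau+1}$$
are independent of all choices, and $g$ is locally homogeneous if and only if $t$ is constant. When $\alpha\wedge\beta=0$, equations \eqref{first} and \eqref{second} are equivalent to
\begin{equation}\label{ab}
\begin{aligned}
d\alpha&=i(\eta+\varphi)\wedge\alpha,&\qquad d\eta&=i(\alpha\wedge\bar\alpha+\beta\wedge\bar\beta),\\
d\beta&=i(\eta-\varphi)\wedge\beta,& d\varphi&=-\tfrac{ib}2(\alpha\wedge\bar\alpha-\beta\wedge\bar\beta).
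\end{aligned}
\end{equation}
For a complex coordinate $z=x+iy$ we write $*dx=dy$, $*dy=-dx$ and $\Delta=\partial_x^2+\partial_y^2$. Thus $df\wedge dz=-i*\!df\wedge dz$ for every function $f$ of $x,y$.

\begin{prop}\label{local}
Let $s$ be a holomorphic function and $u,v$ smooth real functions on a domain $D\subset\C$. Assume that $A=e^{2u}$ and $B=|s|^2e^{2v}$ satisfy $B<A$ and
\begin{equation}\label{system}
\begin{aligned}
-\Delta u&=(2-b)A+(2+b)B,\\
-\Delta v&=(2+b)A+(2-b)B.
\end{aligned}
\end{equation}
Then on $D\times\R$, with coordinates $(z,\theta)$, the metric
\begin{equation}\label{metric}
g=\big(d\theta-\tfrac12*\!d(u+v)\big)^2+(A+B)|dz|^2+2\Re\big(s\,e^{u+v+2i\theta}dz^2\big)
\end{equation}
has Ricci eigenvalues $(2,-b,-b)$, with $\xi=\partial_\theta$, $h=A|dz|^2$ and $t^2=B/A$. Conversely, for $b\ne-2$ every metric with these eigenvalues is locally of this form.
\end{prop}

\begin{proof}
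Define $\alpha,\beta,\eta,\varphi$ by
\begin{equation}\label{forms}
\begin{aligned}
\alpha&=e^{u+i\theta}dz,&\qquad \eta+\varphi&=d\theta-*du,\\
\beta&=s\,e^{v+i\theta}dz,& \eta-\varphi&=d\theta-*dv .
\end{aligned}
\end{equation}
Then $g=\eta^2+|\alpha+\bar\beta|^2$, which is positive definite since $B<A$. The two equations on the left of \eqref{ab} hold identically. Those on the right say that $\Delta(u+v)=-4(A+B)$ and $\Delta(v-u)=-2b(A-B)$, which is \eqref{system}.

For the converse, $h$ and $t$ are invariant under the flow of $\xi$, and descend to the local space of orbits. In an isothermal coordinate $z$ we have $\alpha=e^{u+i\theta}dz$, where $u$ is a function of $z$ and $\theta$ a real function on $M$. Put $A=e^{2u}$ and $B=t^2A$. The equation for $d\alpha$ says that the real form $d\theta-*du-\eta-\varphi$ is a multiple of $dz$, and hence it vanishes. Differentiating gives the first equation in \eqref{system}. Let $v$ be any local solution of the second one. Then $\eta-\varphi+*dv$ is closed, say equal to $d\theta'$. Rotating $\omega$ by $e^{i\chi}$ replaces $(\theta,\theta')$ by $(\theta+\chi,\theta'-\chi)$, so we can assume $\theta'=\theta$. Finally, define $s$ by \eqref{forms}. The equation for $d\beta$ gives $ds\wedge dz=0$, so $s$ is a holomorphic function of $z$.
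\end{proof}

In terms of the Gauss curvature $K_h$ and the Laplacian of $h$, the system implies
\begin{equation}\label{vortex}
K_h=(2-b)+(2+b)t^2,\qquad \Delta_h\log t=-2b(1-t^2)\ \text{ where } t>0.
\end{equation}
For $b>0$ the second equation is the abelian vortex equation \cite{JT}.

\bigskip
\begin{center}Known examples\end{center}
\medskip

{\bf Example 1.} If $s=0$, then $h$ has constant curvature $2-b$ and $\xi$ is Killing. We obtain the Berger spheres for $b<2$, $\Nil$ for $b=2$, and $\SLt$ for $b>2$.

\smallskip

{\bf Example 2.} If $t$ is a positive constant, then $b=0$. With $\sigma>0$ and $\varphi=0$ we get
$$d\omega^1=(\tau-\sigma)\,\omega^2\wedge\eta,\qquad d\omega^2=(\tau+\sigma)\,\eta\wedge\omega^1,\qquad d\eta=2\tau\,\omega^1\wedge\omega^2 .$$
These are left invariant metrics on $SU(2)$ with Ricci eigenvalues $(2,0,0)$, see \cite{Mi}.

\begin{rem*}
In Example 2 the field $\xi$ is not Killing: the identity $C^2=-\Id$ does not make $C$ skew symmetric. We stress this since, to our recollection, \cite{GG} states that complete simply connected manifolds with constant eigenvalues $(2,\rho,\rho)$, $\rho\neq2$, are those of Example 1. Such a statement is incompatible with Example 2, as well as with Theorem~\ref{A}.
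\end{rem*}

We now give a global version of Proposition~\ref{local}. Let $\Sigma$ be a closed Riemann surface with canonical bundle $\mathcal K$ and a conformal metric $h_0$ of constant curvature $K_0$. Let $E$ be a Hermitian holomorphic line bundle of positive degree whose curvature is a constant multiple of the area form, and let $P$ be the unit circle bundle of $E^{-1}$. Fix $m\ge1$ and a holomorphic section $S\not\equiv0$ of $E^m\otimes\mathcal K^2$ with $N>0$ zeros, counted with multiplicity.

Given a local coordinate $z$ and a local holomorphic frame $\mathbf e$ of $E^{-1}$, write the points of $P$ as $e^{2i\theta/m}\mathbf e/|\mathbf e|$, and define $u_0,v_0,s$ by
$$h_0=e^{2u_0}|dz|^2,\qquad |\mathbf e|^{-m}=e^{u_0+v_0},\qquad S(\mathbf e^m)=s\,dz^2 .$$
The following do not depend on $z$ and $\mathbf e$:
\begin{align*}
\eta_0&=d\theta-\tfrac12*\!d(u_0+v_0),& |S|&=|s|e^{v_0-u_0},\\
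Q&=s\,e^{u_0+v_0+2i\theta}dz^2,& K_1&=-e^{-2u_0}\Delta v_0 .
\end{align*}
Indeed, $\eta_0$ is a multiple of the connection form of $P$, and the value of $Q$ at $\zeta\in P$ is $S(\zeta^m)$. By the assumption on $E$, the function $K_1$ is constant and $K_0+K_1>0$. Moreover $K_1-K_0=2\pi N/\operatorname{area}(h_0)>0$. Let $\Delta_0$ be the Laplacian of $h_0$.

\begin{prop}\label{global}
Let $b>0$, and let $u,v$ be smooth functions on $\Sigma$ with
\begin{equation}\label{gsystem}
\begin{aligned}
-\Delta_0u+K_0&=(2-b)e^{2u}+(2+b)|S|^2e^{2v},\\
-\Delta_0v+K_1&=(2+b)e^{2u}+(2-b)|S|^2e^{2v}.
\end{aligned}
\end{equation}
Then
$$g=\big(\eta_0-\tfrac12*\!d(u+v)\big)^2+\big(e^{2u}+|S|^2e^{2v}\big)h_0+2e^{u+v}\Re Q$$
is a real analytic metric on $P$ with Ricci eigenvalues $(2,-b,-b)$ which is not locally homogeneous. Here $h=e^{2u}h_0$ and $t=|S|e^{v-u}$.
\end{prop}

\begin{proof}
Locally $(u_0+u,v_0+v,s)$ solves \eqref{system}, and $g$ is given by \eqref{metric}. We have to check that $t<1$. By \eqref{vortex}, $t\le1$ at a maximum point. If $t=1$ somewhere, the strong maximum principle for $\log t$ gives $t\equiv1$, whereas $S$ has a zero. For the same reason $t$ is not constant. Analyticity follows from elliptic regularity.
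\end{proof}

For $\Sigma=\CP^1$ and $E=\mathcal O(1)$ we have $P=\Sph^3$ and $m=N+4$. The sections $S$ correspond to polynomials $s$ of degree at most $N$, and $|S|^2$ is a constant multiple of $|s|^2/(1+|z|^2)^N$.

\section{Rigidity}

\begin{prop}\label{rigid}
A closed $3$-manifold with constant Ricci eigenvalues $(2,-b,-b)$ and $b\le2/5$ is locally homogeneous.
\end{prop}

\begin{proof}
We can assume $b\ne-2$, and must show that $t$ is constant. If $b\le0$, then $\log t$ is subharmonic where $t>0$, and the claim follows from the strong maximum principle.

Let $0<b\le2/5$. In the coordinates of Proposition~\ref{local}, set $w=v-u$ and
$$s_1=s_z+2w_z\,s,\qquad s_2=(s_1)_z+2(w-u)_z\,s_1 .$$
Since $t^2=|s|^2e^{2w}$, we have $(t^2)_z=\bar s s_1e^{2w}$. The system gives $2w_{z\bar z}=-bA(1-t^2)$ and $4u_{z\bar z}=-AK_h$, and hence
\begin{align*}
(s_1)_{\bar z}&=-bA(1-t^2)\,s,\\
(s_2)_{\bar z}&=\big(\partial_z+2(w-u)_z\big)(s_1)_{\bar z}+2(w-u)_{z\bar z}\,s_1\\
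&=-bA(1-2t^2)\,s_1+A\big(\tfrac12K_h-b(1-t^2)\big)s_1\\
&=\tfrac12A\big(2-5b+(2+7b)t^2\big)s_1 .
\end{align*}
Consider the smooth function
$$F=e^{2(w-u)}|s_1|^2-\tfrac b2(1-t^2)^2 .$$
Its first term equals $|\nabla t|_h^2$ where $t>0$, and vanishes in the interior of $\{t=0\}$. Hence $F$ is globally defined on $M$. The formulas above give $F_z=e^{2(w-u)}s_2\bar s_1$, and then
$$F_{z\bar z}=e^{2(w-u)}\Big(|s_2|^2+\tfrac12A\big(2-5b+(2+7b)t^2\big)|s_1|^2\Big)\ge0 .$$
By the strong maximum principle $F$ is constant. Thus $t\,s_1\equiv0$, which means that $t^2$ is constant.
\end{proof}

\section{Rotationally symmetric solutions}

We now take $s=z^n$ and look for radial solutions of \eqref{system}. From here on we write $z=e^{x+iy}$, and use $A$ and $B$ for the coefficients of $h$ and $t^2h$ with respect to $dx^2+dy^2$. With $A=e^{2U}$ and $B=e^{2V}$, the system becomes
\begin{equation}\label{ode}
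-U''=(2-b)A+(2+b)B,\qquad -V''=(2+b)A+(2-b)B .
\end{equation}

Given $\e_1,\e_2\ge0$, insert the factors $\e_1$ and $\e_2$ in front of $e^{2u}$ and $|s|^2e^{2v}$ in \eqref{system}. The usual contraction argument gives a unique maximal radial solution with $u(0)=v(0)=0$. It is smooth at $z=0$ and depends continuously on $(\e_1,\e_2)$. For this solution
$$A=\e_1e^{2x+2u},\qquad B=\e_2e^{2(n+1)x+2v}.$$
The functions $U'=1+u_x$ and $V'=n+1+v_x$ make sense even if some $\e_i$ vanishes. With $M_A(x)=\int_{-\infty}^xA$ and $M_B(x)=\int_{-\infty}^xB$, they satisfy
\begin{equation}\label{mass}
\begin{aligned}
U'&=1-(2-b)M_A-(2+b)M_B,\\
V'&=n+1-(2+b)M_A-(2-b)M_B .
\end{aligned}
\end{equation}

\begin{prop}\label{symm}
Let $b\ge2$ and $n\ge1$. On $\CP^1$, with $N=2n$ and $s=z^n$, the system \eqref{gsystem} has a solution which is invariant under $z\mapsto e^{iy}z$ and under $z\mapsto1/\bar z$.
\end{prop}

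\begin{proof}
Let $(\e_1,\e_2)=(1-\e,\e)$ with $\e\in[0,1]$. We claim that
$$U'+V'=n+2-4(M_A+M_B)$$
has a zero. Otherwise $M_A+M_B$ is bounded, and by \eqref{mass} the solution exists for all $x$. If $0<\e<1$, then $AB$ is increasing, so $A+B\ge2\sqrt{AB}$ is not integrable. If $\e=0$, then $U'\ge1$ since $b\ge2$, so $A$ is not integrable. The same argument applies to $B$ if $\e=1$. This proves the claim.

The zero $x_0$ is unique and transversal, and hence continuous in $\e$. At $x_0$, the function $V'-U'=n-2b(M_A-M_B)$ equals $n-\frac b2(n+2)<0$ for $\e=0$, and $n+\frac b2(n+2)>0$ for $\e=1$. For some $\e\in(0,1)$ we thus have $U'(x_0)=V'(x_0)=0$. After a translation $x_0=0$, and $U,V$ extend to even solutions of \eqref{ode} on $\R$. Since $U-x$ and $V-(n+1)x$ are smooth at $z=0$, evenness gives the required smoothness at $z=\infty$ as well.
\end{proof}

To reach the threshold $b=2/5$ we use a solution with a single zero. Here the orbits of $\xi$ need not be closed.

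\begin{prop}\label{onezero}
For $2/5<b<2$, the sphere $\Sph^3$ carries a metric with Ricci eigenvalues $(2,-b,-b)$ which is not locally homogeneous.
\end{prop}

\begin{proof}
Let $n=0$ and $(\e_1,\e_2)=(1,\e)$ with $\e\in[0,1]$. Since $U',V'\le1$, the solution exists for all $x$. For $0<\e<1$, the ratio $B/A$ starts at $\e$, and $V'-U'=-2b(M_A-M_B)$ shows that it decreases. For $\e=1$ we have $A=B$.

The function $U'$ is decreasing. It becomes negative, since otherwise $M_A$ would be unbounded, contradicting \eqref{mass}. Hence $A$ and $B\le A$ decay exponentially as $x\to\infty$, locally uniformly in $\e$. It follows that
$$a(\e)=-U'(\infty)>0,\qquad \nu(\e)=\frac{U'(\infty)-V'(\infty)}{a(\e)}$$
are continuous. Clearly $\nu(1)=0$. For $\e=0$ we have the first integral $(U')^2+(2-b)A=1$, so $a(0)=1$ and $M_A(\infty)=2/(2-b)$. Thus $\nu(0)=4b/(2-b)>1$. We fix $\e\in(0,1)$ with $\nu(\e)=1$. Then $U'\to-a$ and $V'\to-2a$ exponentially fast.

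Proposition~\ref{local}, applied to $(U,V,1)$ in the coordinate $x+iy$, gives a metric on $\R^3$ with coordinates $(x,y,\theta)$ and with $t$ non-constant. It is invariant under the linearly independent translations
$$T_1=(0,\,2\pi,\,2\pi),\qquad T_2=(0,\,2\pi/a,\,-3\pi).$$
On the quotient by $T_1$ use the coordinates $z_1=e^{x+iy}$ and $\theta_1=\theta-y$. The metric then has the form \eqref{metric} with $(u,v,s)=(U-x,V-x,1)$, and extends smoothly to $z_1=0$. On the quotient by $T_2$ use $z_2=e^{-a(x+iy)}$ and $\theta_2=\theta+\frac32ay$. The metric has the form \eqref{metric} with
$$(u,v,s)=(U+ax-\log a,\ V+2ax-\log a,\ z_2).$$
Here $u,v$ are bounded solutions of \eqref{system} in a punctured neighborhood of $z_2=0$. They therefore extend smoothly, and so does the metric.

The translation $T_2$ acts in the coordinates $(z_1,\theta_1)$ as a screw motion with non-zero shift, and so does $T_1$ in the coordinates $(z_2,\theta_2)$. Hence $\R^3/\langle T_1,T_2\rangle=\R\times T^2$ is compactified by one circle at each end. The result is a union of two solid tori whose meridians $T_1,T_2$ form a basis of $\pi_1(T^2)$, and is thus diffeomorphic to $\Sph^3$.
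\end{proof}

{\bf Proof of Theorem~\ref{B}.} For $\lambda=2$ the inequality $\rho<-\lambda/5$ reads $b>2/5$. The conditions are necessary by Propositions~\ref{nonpos} and \ref{rigid}. They are sufficient by Proposition~\ref{onezero} if $b<2$, and by Propositions~\ref{symm} and \ref{global} if $b\ge2$. \qed

\section{Seifert manifolds}

On other manifolds we find solutions by letting them bifurcate from Example 1.

\medskip

{\bf Proof of Theorem~\ref{C}.} If $M$ carries such a metric, then $\lambda>0$ by Proposition~\ref{nonpos}. On $M$, or on a double cover, $\xi$ is globally defined. It is a unit Killing field of $\eta^2+|\alpha|^2+|\beta|^2$, and by \eqref{ab} the form $d\eta$ is twice the transverse area form. This metric is thus Sasakian. A closed Sasakian $3$-manifold admits one of the geometries $\Sph^3$, $\Nil$, $\SLt$ by \cite{Ge}. This property passes to free quotients by finite groups, see \cite{MS} and, in the spherical case, \cite{MT}.

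Conversely, let $M$ admit one of these geometries. Then $M=P/\Gamma$, with $P\to\Sigma$ as in Section 2, where $\Gamma$ is a finite group which acts freely, covers isometries of $h_0$, and preserves the connection form up to sign, see \cite{Sc}. The sign is negative precisely when the orientation of $\Sigma$ is reversed.

In the spherical case we can take $P=\Sph^3$ and $\Gamma\subset U(2)$. If the image of $\Gamma$ in $SO(3)$ fixes a non-zero vector, then $\Gamma$ is diagonal in a suitable basis. We then enlarge it by $\diag(1,-1)$ and the interchange of the two coordinates. The new group is finite, and it suffices to find a metric invariant under it. We can thus assume in all cases that $\Delta_0+2K_0$ is invertible on $\Gamma$-invariant functions of mean zero.

Next we choose $S$. Sections of $E^j$ are holomorphic functions on the total space of $E^{-1}$ which have degree $j$ on the fibers. An element $\gamma\in\Gamma$ acts on them by $f\mapsto f\circ\gamma$ or $f\mapsto\overline{f\circ\gamma}$, according to whether it is holomorphic or antiholomorphic. Fix $p\in\Sigma$. For large $j$ there are non-zero sections $f_1,f_2$ of $E^j$ such that $f_1(p)=0$ and $f_2$ has no zero on $\Gamma p$. Let $F_i$ be the product of the images of $f_i$ under all elements of $\Gamma$. Then
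$$Q=F_1\,(F_1\,dF_2-F_2\,dF_1)^2$$
defines a holomorphic section $S\not\equiv0$ of $E^m\otimes\mathcal K^2$, with $m=5j|\Gamma|$. It vanishes at $p$, and $\Re Q$ and $|S|$ are $\Gamma$-invariant.

Consider \eqref{gsystem} with $|S|^2$ replaced by $\e|S|^2$. We regard it as an equation for $(u,v,b)$, where $u,v$ are $\Gamma$-invariant functions of class $C^{2,1/2}$ and $v$ has mean zero. For $\e=0$ it has the constant solution
$$e^{2u}=a:=\frac{K_0+K_1}4,\qquad v=0,\qquad b=\frac{2(K_1-K_0)}{K_0+K_1}>0 .$$
The linearization at this solution is
$$(\dot u,\dot v,\dot b)\mapsto\big(-\Delta_0\dot u-2K_0\dot u+a\dot b,\ -\Delta_0\dot v-2K_1\dot u-a\dot b\big).$$
On functions of mean zero it is triangular and invertible. On constants $(\dot u,\dot b)$ it is invertible since $K_0+K_1\ne0$. The implicit function theorem gives a solution with $b>0$ for small $\e>0$. Proposition~\ref{global}, applied to $\sqrt\e\,S$, now yields a metric on $P$. It is $\Gamma$-invariant, since $\eta_0$ and $*d(u+v)$ change sign together, and hence descends to $M$. \qed

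\section{Deforming the symmetric solutions}

Fix $b\ge2$ and an even integer $n\ge2$, and let $(u_*,v_*)$ be the solution in Proposition~\ref{symm}. Let $U,V,A,B$ be the corresponding even functions of $x$, and $W=V-U=\log t$. Since $t<1$, both $U+V$ and $W$ are strictly concave. Their slopes at $-\infty$ are $n+2$ and $n$. Furthermore, by \eqref{vortex} the curvature $K_h=-U''/A$ is largest at $x=0$, and so is positive there by Gauss--Bonnet. Hence
\begin{equation}\label{bounds}
|U'|,|V'|\le n+1,\qquad W''<0,\qquad W'>0\text{ for }x<0,\qquad U''(0)<0 .
\end{equation}

Let $G$ be the group generated by $z\mapsto-z$ and $z\mapsto1/\bar z$. For $c=(c_2,c_4,\dots,c_n)\in\C^{n/2}$, let $S_c$ be the section given by
$$s_c(z)=z^n+\sum_{k=2,4,\dots,n}\big(c_kz^{n+k}+\bar c_kz^{n-k}\big).$$
Then $|S_c|$ is $G$-invariant. Let $\mathcal Z$ be the set of triples $(u,v,c)$, with $u,v$ $G$-invariant of class $C^{2,1/2}$, which solve \eqref{gsystem} for $S=S_c$.

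\begin{prop}\label{manifold}
Near $(u_*,v_*,0)$, the set $\mathcal Z$ is a smooth manifold of dimension $n$, and it contains no other point with $c=0$ and $u,v$ radial.
\end{prop}

\begin{proof}
The linearization of \eqref{gsystem} in $(u,v,c)$ is Fredholm of index $n$, so for the first claim it suffices to show that it is onto. Put
$$\Lambda=\begin{pmatrix}2-b&2+b\\2+b&2-b\end{pmatrix},\qquad D=\diag(A,B).$$
The matrix $\Lambda$ is symmetric and invertible. In the coordinates $(x,y)$, the linearization in $(u,v)$ is a conformal multiple of $-(\Delta+2\Lambda D)$. It becomes self adjoint after multiplication by $\Lambda^{-1}$. Varying $c_k$ changes $B$, to first order, by $4B\cosh(kx)\Re(c_ke^{iky})$. The cokernel therefore consists of the smooth $G$-invariant solutions of $(\Delta+2\Lambda D)J=0$ on $\CP^1$ whose second component is orthogonal to these functions with respect to $dx\,dy$.

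Expand such a solution in a Fourier series in $y$, and let $J(x)=(p(x),q(x))$ now denote the coefficient of $\cos ky$ or $\sin ky$. By $G$-invariance, $k$ is even and $J$ is an even function. By smoothness at $z=0$, near $x=-\infty$ it is $e^{kx}$ times a smooth function of $e^{2x}$. It satisfies
\begin{equation}\label{jacobi}
J''-k^2J=-2\Lambda DJ,
\end{equation}
and if $2\le k\le n$ also
\begin{equation}\label{orth}
\int_{-\infty}^\infty Bq\,e^{-kx}\,dx=\int_{-\infty}^\infty Bq\cosh(kx)\,dx=0 .
\end{equation}
We have to show that $J=0$. Differentiating \eqref{ode}, one sees that
$$Y=e^{-kx}(k-U',\,k-V')$$
is another solution of \eqref{jacobi}. It reflects the conformal invariance of the system.

\smallskip

{\it Case 1: $2\le k\le n$.} Let $H=\Lambda^{-1}J$ and $H^0=\lim_{x\to-\infty}e^{-kx}H$. The second component of $H$ satisfies
$$\big(e^{-kx}(H_2'+kH_2)\big)'=-2Bq\,e^{-kx}.$$
Integrating over $\R$ and using \eqref{orth}, we get $H_2^0=0$. Since $\Lambda$ and $D$ are symmetric, the Wronskian $\langle H',Y\rangle-\langle H,Y'\rangle$ is constant. Its limit at $+\infty$ is $0$, and its limit at $-\infty$ is
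$$2k\big((k-1)H_1^0+(k-1-n)H_2^0\big).$$
Hence $H^0=0$, and near $-\infty$ we have
$$J(x)=-\frac2k\int_{-\infty}^x\sinh\big(k(x-x')\big)\,\Lambda D(x')J(x')\,dx' .$$
As $D=O(e^{2x})$, the function $\mu(x)=\sup_{x'\le x}e^{-kx'}|J(x')|$ satisfies $\mu\le Ce^{2x}\mu$ for some constant $C$. Thus $J$ vanishes near $-\infty$, and hence everywhere.

\smallskip

{\it Case 2: $k\ge n+2$.} By \eqref{bounds}, both components of the solution $\hat Y(x)=Y(x)+Y(-x)$ are at least $2\cosh kx$. If $J\ne0$, then, since $J$ is bounded, there are a constant $C>0$ and a sign such that $Z=C\hat Y\pm J$ has non-negative components, one of which vanishes at some point $x_1$. Say $Z_1(x_1)=0$, the other case being the same. At $x_1$, equation \eqref{jacobi} gives
$$0\le Z_1''=-2(2+b)BZ_2\le0 .$$
So both components have a minimum with value $0$ at $x_1$. Then $Z\equiv0$, which is impossible since $\hat Y$ is unbounded.

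\smallskip

{\it Case 3: $k=0$.} Here we compare solutions at equal distance from the pole. This amounts to introducing
$$r=e^{-U}\int_{-\infty}^xp\,e^U\,dx',\qquad f=q-r'-rV',$$
so that $p=r'+rU'$ and $q=f+r'+rV'$. Near $-\infty$, both $r$ and $f$ are smooth functions of $e^{2x}$. Substituting into \eqref{jacobi}, and using \eqref{ode} and its derivative, we obtain
\begin{equation}\label{rf}
(e^Ur'')'=-2(2+b)\,e^UBf,\qquad f''=4bBf-W'r'' .
\end{equation}
Notice that $e^Ur''$ and $f'$ tend to $0$ at $-\infty$.

If $f(-\infty)=0$, integrating \eqref{rf} shows that $\mu(x)=\sup_{x'\le x}|f(x')|$ satisfies $\mu\le Ce^{2x}\mu$ near $-\infty$. Hence $f\equiv0$ and $r''\equiv0$, so $r$ is constant. Then $J=r(U',V')$ is both odd and even, and vanishes.

Otherwise we can assume $f(-\infty)>0$. As long as $f>0$ and $x\le0$, equations \eqref{rf} and \eqref{bounds} give first $r''<0$ and then $f''>0$. Thus $f$ stays positive on $(-\infty,0]$, and $r''(0)<0<f'(0)$. Since $J,U,V$ are even, at $x=0$ we have
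$$0=q'-p'=f'+rW'',\qquad 0=p'=r''+rU'' .$$
By \eqref{bounds}, the first equation forces $r(0)>0$ and the second $r(0)<0$. This contradiction proves that the linearization is onto.

\smallskip

Case 3 also shows that the linearization in $(u,v)$ alone is injective, and hence invertible, on radial $G$-invariant functions. This implies the second claim.
\end{proof}

\medskip

{\bf Proof of Theorem~\ref{A}.} Choose $n\ge d+3$ even, and let $\mathcal Z'$ be a small punctured neighborhood of $(u_*,v_*,0)$ in $\mathcal Z$. By Proposition~\ref{global} and elliptic regularity, $\mathcal Z'$ parametrizes a smooth family of real analytic metrics on $\Sph^3$ with Ricci eigenvalues $(2,-b,-b)$. A point of $\mathcal Z'$ is determined by $u$. Indeed, $u$ determines $t$ by \eqref{vortex}, the zeros of $t$ and their orders determine $c$, and then $t$ determines $v$.

An isometry between two of these metrics preserves the orbits of $\xi$, which are the Hopf circles, as well as $h$ and $t$. It thus induces a conformal diffeomorphism $\psi$ of $\CP^1=\Sph^2\subset\R^3$ taking one metric $h$ to the other. By $G$-invariance, the area measures of both metrics have center of mass $0$. Now $\psi$ is the composition of an element of $O(3)$ with a conformal dilation along some axis. A non-trivial dilation strictly increases the height along its axis away from the poles, and hence moves the center of mass. Therefore $\psi\in O(3)$.

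We next show that the isometry groups are finite. Let $X$ be a Killing field of one of our metrics. If the induced rotations of $\Sph^2$ are non-trivial, then $S_c$ vanishes only at their two fixed points. For small $c$ the zeros of $S_c$ lie near $0$ and $\infty$, and are invariant under $z\mapsto-z$. Hence $c=0$ and $u,v$ are radial, which Proposition~\ref{manifold} excludes. So $X=f\xi$ for some function $f$, and $0=\mathcal L_X\eta=df$. Since $\xi$ is not Killing by \eqref{metric}, we get $X=0$.

It remains to select pairwise non-isometric metrics. Consider the $O(3)$-invariant polynomials in finitely many of the coefficients of $u$ with respect to the spherical harmonics. Since $O(3)$ is compact, they separate its orbits. They define smooth functions on $\mathcal Z'$ which agree on isometric metrics. Choose a point where their differentials span a space of maximal dimension $\ell$, and invariants $I_1,\dots,I_\ell$ whose differentials are independent there. Near this point, every invariant is constant on the connected level sets of $I=(I_1,\dots,I_\ell)$. Each of these $(n-\ell)$-dimensional manifolds is thus mapped by $u$, continuously and injectively, into a single $O(3)$-orbit. Hence $\ell\ge n-3\ge d$. Any small $d$-dimensional submanifold on which $I$ is injective is the desired family. \qed

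\begin{rem*}
Integrating \eqref{gsystem} over $\CP^1$ gives
$$\int(1-t^2)\,dA_h=\frac{\pi N}b,\qquad \int t^2\,dA_h=\frac{\pi}{4b}\big(4b-(2-b)N\big).$$
The Hopf circles have length $(N+4)\pi$, so the volume of $\Sph^3$ is $\pi^2N(N+4)/b$. The second identity bounds $N$ when $b<2$. This is the reason for the assumption $b\ge2$ in Theorem~\ref{A}.
\end{rem*}

\end{document}
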